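# Conservative lattices of coupled Anosov maps at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a uniformly hyperbolic lattice of torus maps with finite range coupling which preserves, in every periodic box, the Gibbs measure of a finite range interaction. The coupling is not assumed small. We prove that every translation invariant state of finite specific entropy approaches the set of Gibbs states. We also prove that correlations decay exponentially, uniformly in the box, if and only if the Gibbs measures satisfy a uniform Poincaré inequality. In particular every volume preserving Anosov lattice has a unique SRB state, which mixes exponentially in space and time. Conversely, every finite range analytic spin model is a marginal of the SRB states of such a lattice. This gives an analytic family of coupled cat maps with an exactly solvable critical point.

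## 1. Introduction and Main Results

The chaotic hypothesis of Gallavotti and Cohen [GC] treats a many particle system as an Anosov map, and its stationary state as the SRB measure of that map. For a fixed number of degrees of freedom this measure is unique, mixes exponentially and depends smoothly on parameters. Statistical mechanics needs such statements uniformly in the size of the system, and Bunimovich and Sinai [BS] began the study of coupled map lattices from this point of view. We ask what hyperbolicity alone implies for a conservative lattice, when there is no small parameter.

Let $\mathbb T=\mathbb R/\mathbb Z$ and $\mathcal T=(\mathbb T^m)^{\mathbb Z^d}$. Let $\tau^\xi$ be the translations and $\mu^0$ the Lebesgue measure. A function is *local* if it is $C^\infty$ and depends on finitely many sites. A *lattice map* $S:\mathcal T\to\mathcal T$ commutes with translations and has $(Sx)_0$ local. It restricts to a map $S_N$ of the periodic configurations $\mathcal T_N=(\mathbb T^m)^{V_N}$, where $V_N=(\mathbb Z/N\mathbb Z)^d$. Throughout, $N$ is large.

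We call $S$ an *Anosov lattice* if $S^{-1}$ is also a lattice map and the $S_N$ have complementary invariant projections $P^s,P^u$ with

$$\|DS_N^tP^s\|+\|DS_N^{-t}P^u\|\le C_0\lambda^t,\qquad t\ge0. \tag{1.1}$$

Here $C_0$ and $\lambda<1$ do not depend on $N$. The norm is Euclidean; the sup norm version implies this one (section 2.2).

Given a real local function $h$, the *interaction*, let $H_N=\sum_{\xi\in V_N}h\circ\tau^\xi$ and $\mu_N\propto e^{-H_N}dx$. We call $S$ *conservative for $h$* if $S_N$ preserves $\mu_N$. In that case $\mu_N$ is the SRB measure of $S_N$. Gibbs states of $h$ are understood in the DLR sense. For a local $f:\mathcal T\to\mathbb R^m$ we put

$$\operatorname{div}_hf=\sum_{i=1}^m\big(\partial_{0,i}f_i-f_i\,\partial_{0,i}H\big),\qquad H=\sum_\xi h\circ\tau^\xi .$$

This is a local function, and such functions characterize the Gibbs states (Lemma 3).

A translation invariant probability $\nu$ is *regular* if the relative entropies of its marginals on cubes satisfy $\mathrm{Ent}(\nu_V|\mu^0_V)\le C_\nu|V|$. An *SRB state* is a weak limit point of $T^{-1}\sum_{t=1}^TS^t\nu$ for some regular $\nu$.

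At weak coupling, uniqueness of the SRB state and exponential mixing are well known [BS], [PS], [BK], [JP], [KL]. Bonetto, Falco and Giuliani [BFG] proved in that regime that the state is analytic in the coupling. Away from it, the results we know concern special models. Linear lattices are solved by Fourier analysis [GO], [AFN]. Lattices imitating Toom's or Stavskaya's automaton have several phases [GM], [Ma], [BaK], [dM]. Continuous transitions have been studied numerically since [MH].

**Theorem 1.** *Let $S$ be an Anosov lattice, conservative for $h$.*

1. *If $\nu$ is regular, every limit point of $S^t\nu$ as $t\to\pm\infty$ is a Gibbs state. The SRB states are exactly the Gibbs states invariant under $S$ and under translations.*
2. *Every limit point of $T^{-1}\sum_{t=1}^TS_N^t\mu^0_N$, as $N,T\to\infty$ in any way, is an SRB state.*
3. *Every $S$-invariant extremal Gibbs state is mixing.*
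4. *Let $(S_\varepsilon x)_\xi=(Sx)_\xi+\varepsilon f'(\tau^\xi Sx)$, with $f'$ any local force. For every local $f$ and small $\varepsilon$, all SRB states $\nu$ of $S_\varepsilon$ satisfy $|\nu(\operatorname{div}_hf)|\le C_{f,f'}|\varepsilon|$.*

Item 1 is a deterministic counterpart of Holley's theorem for the stochastic Ising model [Hol], and it holds at phase transitions too. For the corresponding problem for reversible cellular automata see [KT].

**Theorem 2.** *For the same $S$ the following are equivalent, with constants independent of $N$ and of the smooth functions $F,G$.*

1. $\operatorname{Var}_{\mu_N}F\le C\mu_N(|\nabla F|^2)$.
2. *There is $\gamma>0$ such that $|\operatorname{Cov}_{\mu_N}(F\circ S_N^t,G)|\le Ce^{-\gamma|t|}\|F\|_{H^1(\mu_N)}\|G\|_{H^1(\mu_N)}$.*

**Corollary.** *Let $S$ be an Anosov lattice which preserves volume ($h=0$). Then $\mu^0$ is its only SRB state, and $S^t\nu\to\mu^0$ for every regular $\nu$. There is $\gamma>0$ such that, for all local $F,G$,*

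$$|\operatorname{Cov}_{\mu^0}(F\circ\tau^\xi\circ S^t,G)|\le C_{F,G}\,e^{-\gamma(|t|+|\xi|)} .$$

*All SRB states $\nu$ of $S_\varepsilon$ satisfy $|\nu(F)-\mu^0(F)|\le C_{F,f'}|\varepsilon|$.*

An example is $(q,p)\mapsto(p,\,3p-q+W(p))$ on $(\mathbb T^2)^{\mathbb Z^d}$. For $W=0$ it is conjugate to uncoupled Arnold cat maps. By Lemma 2, the Corollary applies to every smooth, translation invariant, finite range coupling with $\sup_{N,p}\|DW\|<1$.

Hyperbolicity puts no restriction on the Gibbs states. Write the site variable as $(q_\xi,p_\xi)\in\mathbb T^r\times\mathbb T^r$. We call $h$ a *two-layer interaction* if $h=\sum_{\eta\in\Delta}\Phi_\eta(q_0,p_\eta)$, with $\Delta$ finite and the $\Phi_\eta$ real analytic.

**Theorem 3.** *For every two-layer $h$ and every large integer $K$ there is an analytic, time reversible Anosov lattice $S$, conservative for $h$, which fixes every Gibbs state. Its SRB states are therefore exactly the translation invariant Gibbs states. The map depends analytically on the parameters of $h$, and $K$ can be fixed on compact sets of parameters. For $h=0$ it is the uncoupled automorphism $\begin{pmatrix}-1&K\\-K&K^2-1\end{pmatrix}$.*

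Every finite range analytic interaction is a marginal of a two-layer one (Appendix A). In Appendix B we obtain an analytic family of Anosov lattices on $(\mathbb T^2)^{\mathbb Z^2}$, uncoupled at $\varepsilon=0$, whose SRB measure loses analyticity at $\varepsilon_c=64/(41\sqrt3)$ with the Ising exponents. So the analyticity found in [BFG] can break down while the lattice stays uniformly hyperbolic.

Dissipative lattices enter only through item 4 of Theorem 1. The couplings in Theorem 3 are built for the purpose, and we claim nothing about the diffusive model of [MH].

The proofs use neither Markov partitions nor cluster expansions. For Theorem 1 we perturb the dynamics, shadow the orbits, and compare the Jacobians seen from the initial and from the final time. The shadowing field is the least squares one of [WHB], and the pairing of opposite perturbations comes from Mermin–Wagner type arguments [Pf]. For Theorem 2 we follow the $L^2$ mass through dyadic frequency scales. This is modeled on the finite dimensional theory of [BT], [FRS] and on the flux argument of [DZ]. The new point is a calculus whose constants do not depend on the dimension. The map of Theorem 3 combines a hyperbolic twist with the reflection of conditional distribution functions used in Monte Carlo methods [Ne]; see [Su] for another deterministic chaotic sampler.

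Section 2 collects preliminary facts. Sections 3 and 4 prove Theorem 1, section 5 proves Theorem 2 and the Corollary, and section 6 proves Theorem 3.

## 2. Anosov Lattices

Constants $C,c,\kappa>0$ may change from line to line. They never depend on $N$, on the time horizon $T$, or on boundary conditions. Indices stand for space-time sites, and we suppress the finitely many components at each site.

### 2.1 Quasi-Local Functions

**Lemma 1** (Combes–Thomas [CT]). *Let $M$ be a matrix of bounded band width, with bounded entries and $\|M^{-1}\|\le C$ on $\ell^2$ or on $\ell^\infty$. Then $|M^{-1}_{zw}|\le2Ce^{-\kappa|z-w|}$.*

*Proof.* Let $\omega$ be multiplication by $\exp(\kappa\min(|z-w|,n))$, with $w$ fixed. Then $\|\omega M\omega^{-1}-M\|=O(\kappa)$ uniformly in $n$, so $\|\omega M^{-1}\omega^{-1}\|\le2C$ for small $\kappa$. Apply this to the unit vector at $w$. ∎

Consider smooth functions of variables attached to sites. A family $u_{z_1\dots z_k}$, $k\ge1$, is *quasi-local* if for every $l\ge0$ there are $C,\kappa$ with

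$$|\partial_{w_1}\cdots\partial_{w_l}u_{z_1\dots z_k}|\le Ce^{-\kappa\operatorname{diam}\{z_1,\dots,z_k,w_1,\dots,w_l\}} .$$

This class is closed under differentiation, under products of families with a common index, and under summation over one of several indices. By Lemma 1 and $\partial M^{-1}=-M^{-1}(\partial M)M^{-1}$, it contains the inverse of a quasi-local band matrix whenever that inverse is uniformly bounded.

### 2.2 Geometric Properties

Suppose (1.1) holds in the sup norm. Along an orbit, the operator $v\mapsto(v_t-DS\,v_{t-1})_{t\in\mathbb Z}$ has a bounded inverse on $\ell^\infty$, with blocks $DS^tP^s$ ($t\ge0$) and $-DS^{-t}P^u$ ($t>0$). Lemma 1 and Schur's test then give (1.1) in the Euclidean norm.

**Lemma 2.** *Suppose $DS_N$ is given by a fixed number of steps of an invertible linear recursion $(v_{i-1},v_i)\mapsto(v_i,v_{i+1})$ whose solutions satisfy $|v_{i-1}|+|v_{i+1}|\ge(2+\delta)|v_i|$, with $\delta>0$ independent of $N$. Then (1.1) holds.*

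*Proof.* If $|v_i|\ge|v_{i-1}|$ then $|v_{i+1}|\ge(1+\delta)|v_i|$, and symmetrically backwards. So the solutions bounded in the future form a space $E^s$ on which $|v_{i+1}|\le|v_i|/(1+\delta)$. It has at least half the dimension, since it contains a limit of the spaces $\{v_n=0\}$. The same holds for $E^u$ in the past. The two spaces lie in opposite cones, so they are complementary, with projections bounded in terms of $\delta$. ∎

### 2.3 Gibbs States

**Lemma 3.** *A probability $\nu$ is a Gibbs state if and only if $\nu(\operatorname{div}_hf\circ\tau^\xi)=0$ for all local $f$ and all $\xi$.*

*Proof.* Necessity is an integration by parts. Conversely, let $V$ be finite and let $H_V$ be the sum of the terms of $H$ involving $V$. The condition says that $e^{H_V}\nu$ has zero derivative in every coordinate of $x_V$. This measure is then invariant under translations of $x_V$, which is the DLR equation. ∎

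**Lemma 4.** *Consider a bounded finite range interaction between two families of spins $\alpha,\beta$, in which each term contains at most one $\beta$ spin. In every Gibbs state the $\beta$ spins are independent given $\alpha$, with their single site conditional laws. Taking the $\alpha$ marginal is an affine bijection onto the Gibbs states of the interaction obtained by integrating out $\beta$.*

*Proof.* The first claim is the DLR equation for finite sets of $\beta$ spins. Now let $A$ be a finite set of $\alpha$ spins, and $B$ a finite set containing all the $\beta$ spins interacting with $A$. The Gibbs kernel in $A\cup B$ samples $\alpha_A$ from the integrated interaction, and then $\beta_B$ given $\alpha$. The laws of the remaining $\beta$ spins do not involve $\alpha_A$. So, given the first claim, the DLR equations in $A\cup B$ and in $A$ are equivalent. ∎

## 3. Perturbed Orbits

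Fix a local $f$, and let $g=\operatorname{div}_hf$ and $g_{t,\xi}=g\circ\tau^\xi\circ S^t$.

**Proposition 5.** *There is $C$ such that, for every finitely supported real array $(a_{t,\xi})_{t\ge1}$,*

$$\mu\Big(\exp\sum a_{t,\xi}\,g_{t,\xi}\Big)\le e^{C|a|_2^2}. \tag{3.1}$$

*Here $\mu$ is either $\mu_N$ or any Gibbs state.*

Entries larger than $\delta$ contribute at most $\|g\|_\infty|a|_2^2/\delta$ to the exponent. We may therefore assume that $|a|_\infty$ is smaller than any fixed constant.

### 3.1 The Shadowing Flow

Fix $N$ and $T$. For a path $\mathbf x=(x_0,\dots,x_T)\in\mathcal T_N^{T+1}$ and real parameters $b_z$, $z=(t,\xi)\in\{1,\dots,T\}\times V_N$, define

$$\Gamma_t^b(x)_\xi=x_\xi+b_{t,\xi}f(\tau^\xi x),\qquad E_t(b,\mathbf x)=x_t-\Gamma^b_t(Sx_{t-1}),\qquad L=D_{\mathbf x}E .$$

If $|b|_\infty$ is small then $\|D\Gamma^b_t-1\|\le1/2$, so $\Gamma_t^b$ is a diffeomorphism.

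On an orbit of $S$, with $b=0$, the equation $Lv=w$ is solved by

$$v_t=\sum_{1\le u\le t}DS^{t-u}P^sw_u-\sum_{t<u\le T}DS^{t-u}P^uw_u .$$

By (1.1) we have $|v|_2\le C|w|_2$, and hence $LL^*\ge c$. Since $L$ is a band matrix, such a bound persists on the set $\mathcal U$ where $|b|_\infty<\delta_1$ and $\mathbf x$ is within sup distance $\delta_1$ of an orbit, for some fixed $\delta_1>0$. On $\mathcal U$ put

$$v^z=-L^*(LL^*)^{-1}\frac{\partial E}{\partial b_z},\qquad W^z=\frac{\partial}{\partial b_z}+v^z\cdot\nabla_{\mathbf x}.$$

Then $W^zE=0$, and the components $v^z_w$ are quasi-local functions of $(b,\mathbf x)$.

Follow the field $\sum_za_zW^z$ from $b=0$, with $\mathbf x$ within $\delta_1/2$ of an orbit. At time $s$ we have $b=sa$, and

$$|\mathbf x(s)-\mathbf x(0)|_\infty\le C|s|\,|a|_\infty . \tag{3.2}$$

So the flow $\Psi_s:\mathbf x(0)\mapsto\mathbf x(s)$ is defined for $|s|\le1$. It conserves $E$. Thus it takes the $S$-orbit of $x$ to an orbit of the perturbed maps $\Gamma_t^{sa}\circ S$, whose initial point we call $\Theta_s(x)$.

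The change of coordinates $\mathbf x\mapsto(x_0,E(b,\mathbf x))$ is triangular with Jacobian one. In these coordinates $\Psi_s$ fixes the second component, so its Jacobian on orbits is $\det D\Theta_s$. Liouville's formula gives

$$\log\det D\Theta_s=\int_0^s\sum_za_z\operatorname{div}_{\mathbf x}v^z\,ds'. \tag{3.3}$$

Since $\Theta_s$ is an injective local diffeomorphism of a torus, it is a diffeomorphism.

### 3.2 The Two Jacobians

Let $\rho\propto e^{-H_N-B}$ be a probability density. We allow $B$ to be a sum of local terms, with uniformly bounded range, overlap and derivatives. We require that $B$ involve only sites at distance more than $C_1T$ from the spatial support of $a$, where $C_1$ is large compared with the ranges of $S^{\pm1}$ and $f$. Set

$$r(s)=\log\frac{\rho(\Theta_sx)\det D\Theta_s(x)}{\rho(x)},\qquad\text{so that}\qquad\rho(e^{r(s)})=1. \tag{3.4}$$

Next define

$$\mathcal J(b,\mathbf x)=\sum_{t=1}^T\big[\log\det D\Gamma_t^b-H_N\circ\Gamma^b_t+H_N\big](Sx_{t-1}),\qquad j(s)=\mathcal J(sa,\mathbf x(s)).$$

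Because $S$ preserves $\mu_N$, on a perturbed orbit $e^{\mathcal J}$ is the Jacobian relative to $\mu_N$ of the diffeomorphism $S^{-T}\,\Gamma_T^bS\cdots\Gamma^b_1S$ at $x_0$. This map does not change the coordinates on which $B$ depends. So $e^{\mathcal J}$ is also its Jacobian relative to $\rho$, and has $\rho$-integral one. Substituting $x_0=\Theta_1(x)$ we get

$$\rho(e^{r(1)+j(1)})=1. \tag{3.5}$$

By (3.3),

$$r'=\sum_za_zr^z,\quad r^z=\operatorname{div}_{\mathbf x}v^z+v^z_0\cdot\nabla\log\rho(x_0);\qquad j'=\sum_za_zj^z,\quad j^z=W^z\mathcal J,$$

where $v^z_0$ is the time zero part of $v^z$. The gradient of $\mathcal J$ is quasi-local, because $\partial\log\det M=\operatorname{tr}M^{-1}\partial M$. Hence $r^z$ and $j^z$ are quasi-local, and

$$|W^{z'}r^z|+|W^{z'}j^z|\le Ce^{-\kappa|z-z'|}.$$

Summing against $a_za_{z'}$ gives

$$|r''(s)|+|j''(s)|\le C|a|_2^2. \tag{3.6}$$

Finally $r(0)=0$ and $\mathcal J(0,\cdot)=0$. Thus $j(0)=0$, and $j'(0)=\sum a_z\,\partial\mathcal J/\partial b_z=\sum a_zg_z=:G$.

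### 3.3 The Gaussian Bound

By (3.6), $j(1)\ge G-C|a|_2^2$ and $r(1)+r(-1)\ge-C|a|^2_2$. Therefore

$$\tfrac12G\le\tfrac12\big(r(1)+j(1)\big)+\tfrac12r(-1)+C|a|_2^2 .$$

The Schwarz inequality, (3.4) and (3.5) give $\rho(e^{G/2})\le e^{C|a|_2^2}$. Replacing $a$ by $2a$ and taking $B=0$ proves (3.1) for $\mu_N$.

For a Gibbs state, $G$ is a local function. Condition on the configuration outside a large cube of side $N$ centered near the support of $G$, and identify the cube with $V_N$. The conditional law is a density $\rho$ as above, with $B$ supported near the boundary of the cube. Moreover $G$ is unchanged if $S$ is replaced by $S_N$. So (3.1) holds for every boundary condition, and hence for $\mu$. ∎

## 4. Approach to Equilibrium

We prove Theorem 1. The entropy inequality $\nu(G)\le\mathrm{Ent}(\nu|\mu)+\log\mu(e^G)$ and (3.1), with $a_z=\nu(g_z)/2C$ on an arbitrary finite set, give

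$$\sum_{t\ge1}\sum_\xi\nu(g_{t,\xi})^2\le4C\,\mathrm{Ent}(\nu|\mu). \tag{4.1}$$

*Item 1.* Let $\nu$ be regular, and regard its marginal $\nu_N$ on a cube of side $N$ as a measure on $\mathcal T_N$. Then $\mathrm{Ent}(\nu_N|\mu_N)\le(C_\nu+2\|h\|_\infty)N^d$. For $t\le T$, and all but $o(N^d)$ sites $\xi$, we have $\nu_N(g_{t,\xi})=\nu(g\circ S^t)$. Letting $N\to\infty$ and then $T\to\infty$ in (4.1),

$$\sum_{t\ge1}\nu(g\circ S^t)^2\le4C(C_\nu+2\|h\|_\infty). \tag{4.2}$$

By Lemma 3 every limit point of $S^t\nu$ is Gibbs. Negative times follow by using $S^{-1}$. Limits of time averages are Gibbs and invariant. Conversely, a translation invariant Gibbs state has marginal densities at most $e^{C|V|}$, so it is regular. If it is $S$-invariant, it is an SRB state.

*Item 2.* By (4.1) and the Schwarz inequality, the integral of $g$ in the averaged measure is $O(T^{-1/2})$, uniformly in $N$. Limit points are thus Gibbs, and they are invariant under $S$ and translations.

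*Item 3.* Let $\mu$ be extremal and invariant, and let $\nu\le k\mu$ be a probability. By (4.1) every limit point of $S^t\nu$ is Gibbs. It is also at most $k\mu$, so by extremality it equals $\mu$. Thus $\mu(F\circ S^t\cdot G)\to\mu(F)\mu(G)$ for continuous $F$ and bounded $G$. By density, $\mu$ is mixing.

*Item 4.* Apply sections 3.1 and 3.2 to the force $f'$, with $a\equiv2\varepsilon$ and $B=0$. By (3.2), the $S_\varepsilon$-orbit of $\Theta_{1/2}(x)$ stays within $C|\varepsilon|$ of the $S$-orbit of $x$ up to time $T$. For a regular $\nu$ let $\tilde\nu=\Theta_{1/2}^{-1}\nu_N$. Then

$$\mathrm{Ent}(\tilde\nu|\mu_N)=\mathrm{Ent}(\nu_N|\mu_N)+\tilde\nu(r(\tfrac12)).$$

By (3.6), $r(\frac12)\le\frac12r(1)+C\varepsilon^2TN^d$. By (3.4) and the entropy inequality, $\tilde\nu(r(1))\le\mathrm{Ent}(\tilde\nu|\mu_N)$. Hence

$$\mathrm{Ent}(\tilde\nu|\mu_N)\le2\,\mathrm{Ent}(\nu_N|\mu_N)+C\varepsilon^2TN^d .$$

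Apply (4.1) to $\tilde\nu$, pass to the $S_\varepsilon$-orbits, and let $N\to\infty$. This gives

$$\Big|\frac1T\sum_{t=1}^T\nu(g\circ S^t_\varepsilon)\Big|\le C|\varepsilon|+C'_\nu T^{-1/2},$$

which proves the claim. ∎

## 5. Decay of Correlations

We first show that item 1 of Theorem 2 implies item 2. We work on the functions of mean zero in $L^2(\mu_N)$. Let $\Lambda=(\nabla^*\nabla)^{1/2}$ and $\|F\|_s=\|\Lambda^sF\|$. The Poincaré inequality says that $\Lambda\ge c$.

Put $\beta=1/32$. Fix a power of two $R\ge2$ with $R^{-\beta}\le(2^\beta-1)/2$, and then $t_0$ with $C_0\lambda^{t_0}\le1/(10R)$. Let $U$ be the unitary operator $UF=F\circ S_N^{t_0}$, and set

$$\Lambda_+=U^{-1}\Lambda U,\qquad\Lambda_-=U\Lambda U^{-1}.$$

### 5.1 Three Dirichlet Forms

**Lemma 6.** *For $B,B'\in\{\Lambda,\Lambda_+,\Lambda_-\}$,*

$$10R\,\|F\|_1\le\|\Lambda_+F\|+\|\Lambda_-F\|, \tag{5.1}$$

$$C^{-1}\|F\|_s\le\|B^sF\|\le C\|F\|_s\qquad(|s|\le2), \tag{5.2}$$

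$$|\langle B^2F,B'^2G\rangle-\langle B'^2F,B^2G\rangle|\le C\big(\|F\|_2\|G\|_1+\|F\|_1\|G\|_2\big). \tag{5.3}$$

*Proof.* Let $\zeta$ be a covector. Testing it on $P^uv+P^sv$ and using (1.1) gives $|\zeta|\le C_0\lambda^{t_0}(|\zeta DS^{t_0}|+|\zeta DS^{-t_0}|)$. Taking $\zeta=dF$ and integrating proves (5.1).

By invariance of $\mu_N$ we have $B^2=\nabla^*q\nabla$. Here $q$ is a symmetric band matrix whose entries are local functions with uniformly bounded range and derivatives. Two integrations by parts give, for vector fields $Y,Z$,

$$\langle\nabla^*Y,\nabla^*Z\rangle=\mu_N\big(\operatorname{tr}(DY\,DZ)+Y\cdot D^2H_N\,Z\big).$$

The operator norm of $D^2H_N$ is bounded. Taking $Y=Z=\nabla F$ and using $\Lambda\ge c$, we get $\mu_N(|D^2F|^2_{HS})\le C\|F\|_2^2$. Because of the band structure, $D(q\nabla F)$ differs from $qD^2F$ by a matrix of Hilbert–Schmidt norm at most $C|\nabla F|$. Therefore

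$$\langle B^2F,B'^2G\rangle=\mu_N\big(\operatorname{tr}(q\,D^2F\,q'D^2G)\big)+O\big(\|F\|_2\|G\|_1+\|F\|_1\|G\|_2\big).$$

All four matrices are symmetric, so the trace is unchanged when $q$ and $q'$ are exchanged. This proves (5.3). It also shows that $U^{\pm1}$ is bounded for $\|\cdot\|_2$. Interpolation and duality give (5.2). ∎

### 5.2 Frequency Cutoffs

The letters $k,\ell,n,n'$ now denote powers of two. Fix a smooth nonincreasing $\varphi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put

$$\varphi_\ell=\varphi(\Lambda/\ell),\qquad\psi_\ell=1-\varphi_\ell,\qquad\chi_\ell=\varphi_\ell-\varphi_{\ell/2}.$$

Then $\chi_\ell$ has spectral support in $[\ell/2,2\ell]$, and $\psi_\ell=\sum_{n\ge2\ell}\chi_n$. A superscript $\pm$ means that $\Lambda$ is replaced by $\Lambda_\pm$.

If $u,u'$ are fixed smooth functions, compactly supported and constant near $0$, then

$$\|[u(B/\ell),u'(B'/\ell)]\|\le C/\ell. \tag{5.4}$$

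To see this let $X=(1+B^2/\ell^2)^{-1}$, and define $X'$ from $B'$ in the same way. Then

$$[X,X']=\ell^{-4}XX'[B^2,B'^2]X'X .$$

By (5.2), $\|X'XF\|_s\le C\ell^s\|F\|$ for $s=1,2$. So (5.3) gives $\|[X,X']\|\le C/\ell$. Now $u(B/\ell)$ is a $C_c^\infty$ function of $X$, and $u'(B'/\ell)$ is one of $X'$. The Fourier inversion formula and $\|[e^{iaX},e^{ibX'}]\|\le|ab|\,\|[X,X']\|$ yield (5.4).

The next lemma says that the frequency is unlikely to have a local maximum in time.

**Lemma 7.** *For $\ell\ge1$ the operator $Z_\ell=\varphi^+_{R\ell}\,\chi_\ell\,\varphi^-_{R\ell}$ satisfies*

$$\|Z_\ell F\|\le C\ell^{-1/8}\,\mathcal N_\ell(F),\qquad\mathcal N_\ell(F)=\sum_n\min(n/\ell,\ell/n)^{3/2}\|\chi_nF\| .$$

*Proof.* Let $\|F\|=1$ and $v=Z_\ell F$. Let $v'$ and $v''$ be obtained by moving, respectively, $\varphi^-_{R\ell}$ and $\chi_\ell$ to the left of the product. By (5.4), they differ from $v$ by at most $C/\ell$ in norm. By (5.2), all three vectors have $\|\cdot\|_2\le C\ell^2$. So the differences have $\|\cdot\|_1\le C\ell^{1/2}$.

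The spectral supports of $v,v',v''$ now give

$$\|\Lambda_\pm v\|\le2R\ell\|v\|+C\ell^{1/2},\qquad\|\Lambda v\|\ge\tfrac12\ell\|v\|-C\ell^{1/2}.$$

By (5.1), $\|v\|\le C\ell^{-1/2}$.

By (5.2), the operator $\varphi^-_{R\ell}$ is bounded for $\|\cdot\|_{\pm2}$, so also $\|Z_\ell G\|\le C\ell^{\mp2}\|G\|_{\pm2}$. Hence

$$\|Z_\ell\chi_nF\|\le C\min\big(\ell^{-1/2},(n/\ell)^2,(\ell/n)^2\big)\|\chi_nF\| .$$

Take a geometric mean with weights $1/4$ and $3/4$, and sum over $n$. ∎

### 5.3 Incoming and Outgoing Mass

Let $F$ be smooth with $\|F\|_1=1$, and let $F_t=U^tF$. Fix a large scale $k$. The constants $C$ below do not depend on $k$, while the constants $C_k$ may. Define

$$p_t=k^{-1}\|\varphi_kF_t\|_1,\qquad b_t=\sup_{\ell\ge k}(k/\ell)^\beta\|(\varphi_\ell-\varphi_k)F_t\|,\qquad z_t=p_t+b_t,$$

$$j_t=\sup_{\ell\ge k}(\ell/k)^\beta\|\varphi^+_{2\ell}\psi_\ell F_t\|,\qquad d_t=\|DF_t\|,\qquad D=\varphi_k-\varphi_k^+ .$$

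Thus $p_t$ and $b_t$ measure the low and the high frequencies. The quantity $j_t$ measures the mass which is not about to move to higher frequency, and $d_t$ the mass crossing the scale $k$.

We have $\|\chi_nF_t\|\le2(k/n)p_t$ for $n\le k$, and $\|\chi_nF_t\|\le(n/k)^\beta b_t$ for $n>k$. Hence

$$\mathcal N_\ell(F_t)\le C(\ell/k)^\beta z_t\quad(\ell\ge k),\qquad\|F_t\|_{-1}\le C_kz_t. \tag{5.5}$$

We prove four inequalities.

**(a)** $\ b_{t+1}\le2^{-\beta}b_t+j_t+Cp_t$.

For $\ell\ge2k$ we have $\|(\varphi_\ell-\varphi_k)F_{t+1}\|=\|\varphi_\ell^+\psi_k^+F_t\|$. Split $F_t$ using

$$1=\varphi_k+(\varphi_{\ell/2}-\varphi_k)+\psi_{\ell/2}.$$

The first term contributes at most $k^{-1}\|\Lambda_+\varphi_kF_t\|\le Cp_t$. The other two contribute at most $(\ell/2k)^\beta b_t$ and $j_t$.

**(b)** $\ j_t\le\frac12j_{t-1}+Ck^{-1/8}z_t$.

Write $\psi_\ell=\sum_{n\ge2\ell}\chi_n(\psi^-_{Rn}+\varphi^-_{Rn})$. For the first kind of term,

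$$\|\chi_n\psi^-_{Rn}F_t\|\le\|\varphi_{2Rn}\psi^-_{Rn}F_t\|=\|\varphi^+_{2Rn}\psi_{Rn}F_{t-1}\|\le(k/Rn)^\beta j_{t-1}.$$

For the second kind use $\varphi^+_{2\ell}=\varphi^+_{2\ell}\varphi^+_{Rn}$. Lemma 7 and (5.5) give

$$\|\varphi^+_{2\ell}\chi_n\varphi^-_{Rn}F_t\|\le\|Z_nF_t\|\le Cn^{-1/8}(n/k)^\beta z_t .$$

Sum over $n$ and multiply by $(\ell/k)^\beta$. The choice of $R$ and the inequality $2\beta<1/8$ give (b).

**(c)** With $y_t=\langle F_t,\varphi_kF_t\rangle$,

$$d_t^2\le y_t-y_{t+1}+Cj_t(z_t+j_t)+Ck^{-1/4}z_t^2,\qquad0\le y_t\le Ck^2z_t^2 .$$

The bound on $y_t$ follows from $\varphi_k\le\varphi_{2k}^2$ and $\Lambda\ge c$. Next we have the identity

$$D-D^2=\varphi_k\psi_k+\varphi_k^+\psi_k^+-(\varphi_k^+\psi_k+\psi_k\varphi_k^+).$$

The first two terms on the right are nonnegative, and $\langle F_t,DF_t\rangle=y_t-y_{t+1}$. So it remains to bound $\langle\varphi_k^+\psi_kF_t,F_t\rangle$. We split the second entry using $1=\psi_{k/2}+\varphi_{k/2}$.

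The first part equals $\langle\varphi^+_{2k}\psi_kF_t,\ \varphi_k^+(\chi_k+\psi_k)F_t\rangle$, which is at most $j_t(2p_t+j_t)$ in modulus.

The second part is $\langle QF_t,F_t\rangle$, where

$$Q=\varphi_{k/2}\varphi^+_k\psi_k=[\varphi_{k/2},\varphi_k^+]\psi_k .$$

Only $n'\le k\le n$ contribute to $\langle Q\chi_nF_t,\chi_{n'}F_t\rangle$. By (5.4) and (5.2) such a term is at most

$$C\min\big(k^{-1},(n'/n)^2\big)\,\|\chi_nF_t\|\,\|\chi_{n'}F_t\| .$$

The sum is therefore at most $Ck^{-1/4}\mathcal N_k(F_t)^2$, and (5.5) applies.

**(d)** $\ 10R\,p_t\le2(p_{t-1}+p_t+p_{t+1})+C(d_{t-1}+d_t)$.

Let $x_t=\varphi_kF_t$, so that $DF_t=x_t-U^{-1}x_{t+1}$. By (5.1) and (5.2),

$$10R\|x_t\|_1\le\|x_{t+1}\|_1+\|x_{t-1}\|_1+C\|DF_t\|_1+C\|DF_{t-1}\|_1 .$$

Moreover $\|DF_t\|_2\le Ck^2(p_t+p_{t+1})$. Interpolation gives

$$k^{-1}\|DF_t\|_1\le C\,d_t^{1/2}(p_t+p_{t+1})^{1/2},$$

and Young's inequality yields (d).

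### 5.4 Exponential Mixing

Let $T\ge0$ and let $\gamma>0$ be small. Put

$$w_t=e^{\gamma\min(t,\,2T-t)},\qquad[u]^2=\sum_{t\ge0}w_t^2u_t^2 .$$

The sequences $z_t$ and $d_t$ are bounded. Their values at $t=-1,0$, and $j_0$, are at most $C_k$. By (b), $j_t$ is bounded for $t\ge0$. So all the norms $[\,\cdot\,]$ below are finite.

A shift by one time step changes such a norm by a factor at most $e^\gamma$, plus an initial term. Thus (a), (b) and (d) give

$$[z]\le C([p]+[j])+C_k,\qquad[j]\le Ck^{-1/8}[z]+C_k,\qquad[p]\le C[d]+C_k .$$

Summation by parts gives $\sum w_t^2(y_t-y_{t+1})\le y_0+2\gamma\sum w_t^2y_t$. So (c) gives

$$[d]^2\le C+C(\gamma k^2+k^{-1/4})[z]^2+C[j]([z]+[j]).$$

Altogether,

$$[z]^2\le C(k^{-1/8}+\gamma k^2)[z]^2+C_k(1+[z]).$$

Choose $k$ large and then $\gamma$ small, so that the first coefficient is below $1/2$. Then $[z]\le C_k$, independently of $T$ and $N$. In particular $z_T\le C_ke^{-\gamma T}$, and by (5.5)

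$$|\langle U^TF,G\rangle|\le C_ke^{-\gamma T}\|F\|_1\|G\|_1 .$$

Times which are not multiples of $t_0$ are absorbed in $F$, and negative times follow by exchanging $F$ and $G$. This proves item 2 of Theorem 2.

Conversely, assume item 2. Let $F$ have mean zero, $\|F\|=1$ and $\|\nabla F\|=\delta$, and let $M=\sup_{N,x}\|DS_N\|\ge1$. Taking $G=F\circ S_N^t$ we get

$$1\le Ce^{-\gamma t}(1+\delta)(1+M^t\delta).$$

Fix $t$ with $Ce^{-\gamma t}<1/4$. Then $\delta>M^{-t}$, which is item 1. ∎

*Proof of the Corollary.* For $h=0$ the only Gibbs state is $\mu^0$, so Theorem 1 gives the first two claims. The Poincaré inequality holds by tensorization, and Theorem 2 gives decay in $t$, uniformly in $\xi$ and $N$. For $|\xi|>C|t|+C_{F,G}$ the two functions are independent. Together these give decay in $|t|+|\xi|$.

Finally, integrating out one coordinate at a time writes $F-\mu^0(F)$ as a finite sum of partial derivatives of local functions. So item 4 of Theorem 1 applies to it. ∎

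## 6. Lattices with Prescribed Gibbs States

We prove Theorem 3. Given $p$, the spins $q_\xi$ are independent, with positive analytic densities

$$\pi_\xi(u|p)\propto\exp\Big(-\sum_\eta\Phi_\eta(u,p_{\xi+\eta})\Big).$$

Let $F_\xi(\cdot\,;p)$ be the Knothe–Rosenblatt map of this density. Its $i$-th component is

$$\int_0^{u_i}\pi_\xi(v\,|\,u_1,\dots,u_{i-1},p)\,dv\quad\bmod1 ,$$

where the integrand is the conditional density of the $i$-th coordinate given the previous ones. This map is a triangular analytic diffeomorphism of $\mathbb T^r$. It depends analytically on finitely many $p_\eta$, and it takes $\pi_\xi$ to Lebesgue measure. Define $G_\xi(\cdot\,;q)$ in the same way from the law of $p_\xi$ given $q$.

Define $I_1(q,p)=(q',p)$ and $I_2(q,p)=(q,p')$ by

$$F_\xi(q'_\xi;p)+F_\xi(q_\xi;p)=Kp_\xi,\qquad G_\xi(p'_\xi;q)+G_\xi(p_\xi;q)=Kq_\xi\qquad\bmod1, \tag{6.1}$$

and put $S=I_2I_1$. Both $I_1$ and $I_2$ are analytic lattice maps and involutions. So $S^{-1}=I_1SI_1$ is a lattice map, and $S$ is reversible. For $h=0$ the maps $F_\xi,G_\xi$ are the identity, and we obtain the stated matrix.

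Given $p$, the variables $F_\xi(q_\xi;p)$ are independent and uniform, both under $\mu_N$ and under any Gibbs state (Lemma 4). The map $I_1$ reflects each of them, so it preserves these measures. The same is true of $I_2$, and hence of $S$.

Write an orbit as the sequence $\dots,q,p,q',p',\dots$. Its linearization, from (6.1), has the form

$$A_iv_{i+1}+A'_iv_{i-1}=(K-B_i)v_i .$$

Here $A_i,A_i'$ are invertible and block diagonal, and $B_i$ is a band matrix. Their norms are at most some $M$, which does not depend on $K$ or $N$ and is uniform on compact sets of parameters. Thus

$$|v_{i+1}|+|v_{i-1}|\ge(K/M-1)|v_i| .$$

For $K>3M$, Lemma 2 shows that $S$ is an Anosov lattice. Theorem 1 identifies its SRB states. ∎

## Appendix A. General Finite Range Interactions

Let $h_0(q_\Delta)$ be any real analytic interaction on $(\mathbb T^k)^{\mathbb Z^d}$, with $\Delta$ finite. Let $P_\varrho$ be the product Poisson kernel on $\mathbb T^k$. The Fourier coefficients of $e^{-h_0}$ decay exponentially. So for $\varrho$ close to $1$,

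$$e^{-h_0(q_\Delta)}=\int w(p)\prod_{\eta\in\Delta}P_\varrho(q_\eta-p^\eta)\,dp ,$$

with $w$ analytic on $(\mathbb T^k)^\Delta$ and uniformly close to $e^{-h_0}$, hence positive.

Attach one variable $p_\xi\in(\mathbb T^k)^\Delta$ to each site, with energy

$$-\log w(p_\xi)-\sum_\eta\log P_\varrho(q_{\xi+\eta}-p_\xi^\eta).$$

Add free coordinates to $q_\xi$ so that the two layers have the same dimension. This is a two-layer interaction. By Lemma 4 and Theorem 3, taking the marginal is an affine bijection from the SRB states of the associated lattice onto the translation invariant Gibbs states of $h_0$.

## Appendix B. An Exactly Solvable Critical Point

Take $d=2$ and $r=1$. For $0\le\varepsilon\le0.95$ let

$$h_\varepsilon=-\sum_{\eta\in\{0,e_1,e_2\}}\log\big(1+\varepsilon\,u(q_0)u(p_\eta)\big),\qquad u(\theta)=\frac{9\cos2\pi\theta-\cos6\pi\theta}8 .$$

With $c=\cos2\pi\theta$ we have $u=(3c-c^3)/2$, so $|u|\le1$. Also $u(\theta+\frac12)=-u(\theta)$ and $\int u^2=41/64=:\kappa$.

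Let $S^{(\varepsilon)}$ be the family given by Theorem 3, with $K$ fixed, and let $\varepsilon_c=1/(\sqrt3\,\kappa)\approx0.901$. Let $O$ be the linear combination of $u$ and $u^3$ with $\int Ou=\kappa^{1/2}$ and $\int Ou^3=\kappa^{3/2}$.

**Theorem B.** *The limit $\mu^{SRB}=\lim_N\mu_N$ exists for every $\varepsilon$, and the following hold.*

1. *For $\varepsilon\le\varepsilon_c$ it is the only SRB state and attracts every regular state. For $\varepsilon>\varepsilon_c$ the SRB states form a segment with mixing endpoints $\mu^\pm$, and $\mu^\pm(O(q_0))\sim\pm c(\varepsilon-\varepsilon_c)^{1/8}$.*
2. *At $\varepsilon_c$ we have $\mu^{SRB}(O(q_0)O(q_{ne_1}))\sim c\,n^{-1/4}$.*
3. *The function $\varepsilon\mapsto\mu^{SRB}(O(q_0)O(p_0))$ is analytic for $\varepsilon\ne\varepsilon_c$. Its derivative diverges logarithmically at $\varepsilon_c$.*
4. *The lattice mixes exponentially, uniformly in $N$ in the sense of Theorem 2, if and only if $\varepsilon<\varepsilon_c$.*

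### B.1 Reduction to the Ising Model

The angles $q_\xi,p_\xi$ sit on the vertices $v$ of the honeycomb lattice, and we call them $\theta_v$. Let $x=\kappa\varepsilon$. Introduce spins $\sigma_e=\pm1$ on the edges and $\omega_v=\pm1$ on the vertices, and consider the two weights

$$\prod_v\prod_{e\ni v}\big(1+\sqrt\varepsilon\,\sigma_eu(\theta_v)\big),\qquad\prod_v\prod_{e\ni v}\big(1+\sqrt x\,\sigma_e\omega_v\big).$$

Summing over $\sigma$ gives $h_\varepsilon$ in the first case. In the second it gives the Ising model with $\tanh J=x$.

For every polynomial $P$ of degree at most three, and $\omega=\pm1$ uniform,

$$\int P(\sqrt\varepsilon\,u)=\mathbb E\,P(\sqrt x\,\omega),\qquad\int O\,P(\sqrt\varepsilon\,u)=\mathbb E\,\omega P(\sqrt x\,\omega).$$

Every vertex has degree three. So the two weights induce the same interaction on $\sigma$, and $O(\theta_v)$ and $\omega_v$ have the same conditional mean given $\sigma$. By Lemma 4 there is an affine, translation covariant bijection between the Gibbs states of $h_\varepsilon$ and those of the Ising model. Under it, and also on the tori,

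$$\mu\Big(\prod_{v\in A}O(\theta_v)\Big)=\Big\langle\prod_{v\in A}\omega_v\Big\rangle\qquad\text{for every finite }A. \tag{B.1}$$

### B.2 The Phase Diagram

We use the following known facts on the honeycomb Ising model, whose critical point is $x_c=1/\sqrt3$.

- For $x>x_c$ and $z=e^{-2J}$, the spontaneous magnetization $M$ satisfies $M^8=1-16z^3(1+z^3)(1-z)^{-3}(1-z^2)^{-3}$ ([Na]; see [CIM, Proposition 1.5]). It vanishes for $x\le x_c$, where the Gibbs state is unique.
- For $x>x_c$ there are exactly two extremal Gibbs states, the plus and the minus state [GH].
- At $x_c$ the two-point function is asymptotic to a constant times the distance to the power $-1/4$ [CIM, Theorem 1.1].
- The pressure per cell is $2\log2+3\log\cosh J+\mathcal P(x)$, where [Hou]

$$\mathcal P(x)=\frac1{8\pi^2}\iint_{[0,2\pi]^2}\log\big[(1-3x^2)^2+2x^2(1-x^2)\big(3-\cos a-\cos b-\cos(a+b)\big)\big]\,da\,db .$$

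Limit points of $\mu_N$ are Gibbs states invariant under $\theta\mapsto\theta+\frac12$. There is only one such state, so $\mu^{SRB}$ exists. Items 1 and 2 follow from (B.1) and Theorems 1 and 3.

By convexity of the pressure, the function in item 3 equals $x+(1-x^2)\mathcal P'(x)/3$. The argument of the logarithm vanishes only at $x=x_c$, $a=b=0$, where it has a nondegenerate minimum. So $\mathcal P$ is analytic away from $x_c$, and $\mathcal P''$ diverges logarithmically there.

For item 4 we check the Poincaré inequality. Let first $\varepsilon\ge\varepsilon_c$, and take $F=\sum_\xi O(q_\xi)$. Then $\mu_N(|\nabla F|^2)\le CN^2$. The correlations (B.1) are nonnegative, and their limits are not summable. So $N^{-2}\operatorname{Var}F\to\infty$, and the inequality fails.

Now let $\varepsilon<\varepsilon_c$. The Ising susceptibility is bounded on the tori, by sharpness and the Simon–Lieb inequality [DT]. By [BD], a ferromagnetic Ising model of bounded degree and bounded susceptibility satisfies

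$$\operatorname{Var}F\le C\sum_v\mathbb E\operatorname{Var}_vF ,$$

where $\operatorname{Var}_v$ is the variance in the spin at $v$ with respect to the uniform measure.

This inequality passes from $\omega$ to $\sigma$. Indeed, write

$$\operatorname{Var}F=\mathbb E\operatorname{Var}(F|\omega)+\operatorname{Var}\mathbb E(F|\omega).$$

Given $\omega$, the $\sigma_e$ are independent, with densities bounded above and below. So the first term is at most $C\sum_e\mathbb E\operatorname{Var}_eF$. Flipping $\omega_v$ changes only the laws of three spins, by a bounded density. The square of the resulting change in $\mathbb E(F|\omega)$ is at most $C\sum_{e\ni v}\mathbb E(\operatorname{Var}_eF|\omega)$. This bounds the second term in the same way.

The same argument passes from $\sigma$ to $\theta$. The Poincaré inequality on the circle and Theorem 2 complete the proof. ∎
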